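\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ga}{\gamma}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\begin{document}
\title{Concentration and oscillation analysis of the interior of Einstein--Yang--Mills black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Numerical work of the 1990s led to the conjecture that a generic static, spherically symmetric black hole of the $SU(2)$ Einstein--Yang--Mills equations has no inner horizon, and that its metric oscillates infinitely often on the way to the singularity. We prove this for all horizon data outside a meagre set of measure zero. We first classify all interiors into four types and show that the oscillating type consists of an infinite sequence of Liouville bubbles. For an open set of data, a balance between adjacent bubbles gives a recurrence law, and the mass function oscillates between $0$ and $\infty$. This set contains every asymptotically flat colored black hole with a given horizon radius $\rho>1$ and sufficiently many nodes. In particular, there are static, asymptotically flat black holes with an infinitely oscillating spacelike singularity.
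\end{abstract}
\tableofcontents

\section{Introduction}
This paper concerns the system
\begin{equation}\label{eym}
\begin{cases}
rA'+(1+2w'^2)A=1-V^2/r^2,\\
r^2Aw''+\bigl(r(1-A)-V^2/r\bigr)w'+wV=0,\\
rC'=2w'^2C,
\end{cases}
\qquad V:=1-w^2 .
\end{equation}
These are the $SU(2)$ Einstein--Yang--Mills equations for the metric $-AC^2dt^2+A^{-1}dr^2+r^2d\Omega^2$ and a purely magnetic connection with amplitude $w(r)$. The mass function is $m=r(1-A)/2$. Nondegenerate event horizons are parametrized by
\[
\cH=\{\xi=(\rho,\omega)\in\mathbb R^2\ |\ |1-\omega^2|<\rho\}.
\]
For each $\xi\in\cH$ there is a unique solution which is regular at $r=\rho$ and satisfies $A(\rho)=0$, $w(\rho)=\omega$, $C(\rho)=1$. It has $A'(\rho)>0$. Its \emph{interior} is the maximal interval $(r_-,\rho)$ on which it exists with $A<0$. The data $\omega=\pm1$ give the Schwarzschild solution. The datum $\omega=0$, $\rho>1$ gives the Reissner--Nordstr\"om solution, with an inner horizon at $r_-=1/\rho$.

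The exterior region is well understood. A solution is called a \emph{colored black hole} if $A>0$ and $|w|<1$ on $(\rho,\infty)$, and $A\to1$, $|w|\to1$ as $r\to\infty$. Such solutions were found numerically in \cite{VG,Bi,KM}, after the discovery of the Bartnik--McKinnon solitons \cite{BK}. Smoller--Wasserman--Yau \cite{SWY} and Breitenlohner--Forg\'acs--Maison \cite{BFM} proved that, for every $\rho>0$, there are colored black holes for which $w$ has arbitrarily many zeros in $(\rho,\infty)$.

The interior was explored by Donets--Gal'tsov--Zotov \cite{DGZ} and by Breitenlohner--Lavrelashvili--Maison \cite{BLM}. They found three kinds of exceptional solutions: those with an inner horizon, those with a Schwarzschild type singularity, and those with a pseudo Reissner--Nordstr\"om singularity. For all other data they observed repeated cycles of mass inflation with rapidly growing amplitude. On the basis of numerics and a truncated planar system, they conjectured that the generic interior oscillates infinitely many times.

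On the rigorous side, Smoller--Wasserman \cite{SW} showed that colored black holes extend to all $r>0$. Zotov \cite{Z} studied local solutions near $r=0$ by dynamical systems methods and obtained local solutions with oscillating metric. Infinite oscillation is also known in Bianchi cosmologies \cite{We,Ri}, and Kasner bounces have been established inside black holes with scalar hair \cite{LV}. To our knowledge, it has not been proved that generic horizon data of \eqref{eym} oscillate, nor that any colored black hole does.

We prove both statements. The guiding idea comes from Naimen's analysis \cite{N} of $-\Delta u=\lambda h(u)e^{u^p}$ in a disc for $p>2$; see also the heuristic discussion in \cite{MM}. There, scaling detects one Liouville bubble after another, an integral identity between adjacent bubbles gives a recurrence, and the infinite sequence of bubbles explains an infinite oscillation. We show that the same mechanism governs the interior of \eqref{eym}.

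\subsection{Concentration estimates}
In the interior we put $a=C\sqrt{-A}$, so that $a^2$ is the coefficient of $dt^2$ in the metric. We also put $M=a^2V^2$ and introduce a time $\tau$ by $d\tau=dr/(Cr^2A)$. It increases as $r$ decreases.

\begin{theorem}\label{thm1}
Every $\xi\in\cH$ is of exactly one of the following types. The limits are taken as $r\to0^+$.
\begin{enumerate}
\item[(I)] $r_->0$, the solution extends analytically across $r_-$, and $A(r_-)=0>A'(r_-)$.
\item[(S)] $r_-=0$, $m\to m_0\in(0,\infty)$, and $w=\pm1+O(r^2)$.
\item[(P)] $r_-=0$, $w\to w_0\ne\pm1$, $r^2A\to-(1-w_0^2)^2$, and $w'^2\to1$.
\item[(O)] $r_-=0$, and each of $V^2/(r^2|A|)$ and $w'^2$ has lower limit $0$ and upper limit $\infty$.
\end{enumerate}
In case (O), the local maximum points of $a$ near $0$ form a sequence $r_1>r_2>\cdots\to0$. If $\tau_j$ are the corresponding times and $\mu_j^2=M(\tau_j)$, then
\begin{equation}\label{bubble}
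\log\frac{2M(\tau_j+s/\mu_j)}{\mu_j^2}\to\zeta(s):=\log\frac2{\cosh^2s}
\end{equation}
locally uniformly in $s\in\mathbb R$ as $j\to\infty$.
\end{theorem}

The profile satisfies $-\zeta''=e^\zeta$ and $\int_{\mathbb R}e^\zeta ds=4$. With $R=\sqrt8\,e^s$, we have $\zeta-2\log R=\log(64/(8+R^2)^2)$, which is the standard bubble of \cite{N}. Note also that the sectional curvature $(1-A)/r^2$ of the planes tangent to the symmetry spheres diverges whenever $r_-=0$.

We say that a solution of type (O) is \emph{regular} if $V$ and $CAw'$ have finite nonzero limits as $r\to0^+$. The symbol $\sim$ means that the ratio tends to $1$.

\begin{theorem}\label{thm2}
The regular data of type (O) form an open subset of $\cH$. For each of them, $x_j:=8/w'(r_j)^2$ tends to infinity, and
\begin{equation}\label{rec}
\frac{\mu_j}{\mu_{j+1}}\sim x_j,\qquad 2\log\frac{r_j}{r_{j+1}}\sim x_j,\qquad \log x_{j+1}\sim x_j .
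\end{equation}
Moreover, $\liminf_{r\to0^+}m=0$ and $\limsup_{r\to0^+}m=\infty$.
\end{theorem}

The last formula in \eqref{rec} agrees, to leading order, with the heuristic growth law of \cite{DGZ}.

\subsection{Oscillation of black holes}
The next theorem shows that infinite sequences of bubbles occur in asymptotically flat solutions.

\begin{theorem}\label{thm3}
For every $\rho>1$ there is $\omega_0>0$ such that $(\rho,\omega)$ is regular of type (O) whenever $0<|\omega|<\omega_0$. Consequently, there is $n_0$ such that every colored black hole with horizon radius $\rho$ and at least $n_0$ zeros of $w$ in $(\rho,\infty)$ is regular of type (O).
\end{theorem}

By \cite{SWY,BFM}, this applies to infinitely many black holes for each $\rho>1$. Our last result is the conjectured genericity.

\begin{theorem}\label{thm4}
The set of $\xi\in\cH$ which are not of type (O) is meagre and has Lebesgue measure zero.
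\end{theorem}

\begin{remark}
The colored black holes form a thin subset of $\cH$, so Theorem \ref{thm3} does not follow from Theorem \ref{thm4}. We do not determine the type of every colored black hole, and the numerics of \cite{DGZ,BLM} indicate that some are exceptional. We also do not claim that almost every solution of type (O) is regular.
\end{remark}

\subsection{Idea and organization}
As in \cite{N}, we divide by the size of the current bubble, identify the limit profiles, and then examine what remains outside the bubble. Here the size is a single, eventually monotone function $N$. The scaled equations converge to a system on a sphere, which compactifies the truncated system of \cite{DGZ,BLM}. Normalizations of this kind are customary in homogeneous cosmology \cite{We,Ri}. The balance between adjacent bubbles is obtained by integrating the third equation in \eqref{eym}.

The difficulty absent from \cite{N} is that the sequence of bubbles can terminate. We exclude this by a criterion which freezes $V$ and $CAw'$ for all later times. For genericity, we use the linearized mass identity underlying the first law of black hole mechanics. It shows that an open set of exceptional data would extend up to the Schwarzschild solution, where a Wronskian identity rules it out.

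Section \ref{sec:pre} collects the tools. Section \ref{sec:fin} treats the types (I) and (S). Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{sec:inf}, Theorem \ref{thm3} in Section \ref{sec:bh}, and Theorem \ref{thm4} in Section \ref{sec:gen}. The letter $c$ denotes positive constants, and we pass to subsequences without relabeling.

\section{Preliminaries and key tools}\label{sec:pre}
\subsection{Local solutions}
We use the following classical fact; see \cite[Proposition 1]{BFM}. Let $\Lambda>0$, and let $F,G$ be analytic near $(0,u_0,0)$ and in any parameters. Then the system
\begin{equation}\label{fuchs}
t\frac{du}{dt}=tF(t,u,v),\qquad t\frac{dv}{dt}=-\Lambda v+tG(t,u,v)
\end{equation}
has exactly one solution with $(u,v)\to(u_0,0)$ as $t\to0$ from a given side. This solution is analytic near $t=0$ in $t$, $u_0$ and the parameters.

\begin{lemma}\label{lem:loc}
(i) If $r_0>0$ and $|1-w_0^2|\ne r_0$, there is a solution $(A,w)$ near $r_0$ with $A(r_0)=0$ and $w(r_0)=w_0$, analytic in $(r,r_0,w_0)$. On either side of $r_0$ it is the only solution with $A\to0$, $w\to w_0$ and $w'$ bounded.

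(ii) For $m_0>0$, $\beta_0\in\mathbb R$ and each sign, there is exactly one solution with $m\to m_0$, $w\to\pm1$, $w'/r\to\beta_0$ as $r\to0^+$. The functions $m$, $w'/r$ and $(w\mp1)/r^2$ are analytic in $(r,m_0,\beta_0)$ near $r=0$.
\end{lemma}
\begin{proof}
We have $(Aw')'=-wV/r^2-2Aw'^3/r$. For (i), take $t=r-r_0$, $u=w$ and
\[
v=\Bigl(\frac At-\frac{r_0^2-V^2}{r_0^3},\ \frac{Aw'}t+\frac{wV}{r_0^2}\Bigr).
\]
This gives \eqref{fuchs} with $\Lambda=1$. If $A\to0$ and $w'$ is bounded, the equations for $A'$ and $(Aw')'$ show that $v\to0$.

For (ii), put $\beta=w'/r$ and $b=(w\mp1)/r^2$. Then
\[
m'=r(r-2m)\beta^2+\frac{V^2}{2r^2},\quad (r-2m)\beta'=-\beta+\frac{V^2\beta-wV}{r^2},\quad rb'=\beta-2b,
\]
and $V/r^2$ is a polynomial in $(r,b)$. So $u=(m,\beta)$ and $v=b-\beta/2$ solve \eqref{fuchs} with $t=r$ and $\Lambda=2$.
\end{proof}

\subsection{Key identities and scaling}
From \eqref{eym} we get
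\begin{equation}\label{div}
(CrA)'=C(1-V^2/r^2),\qquad (CAw')'=-CwV/r^2 .
\end{equation}
A dot denotes $d/d\tau$. We define
\[
h=-CrA,\quad \Pi=CAw',\quad \kappa=\dot a/a,\quad g=h-\kappa,\quad K=a^2r^2,\quad E=2r^2\Pi^2 .
\]
The original unknowns are recovered by
\begin{equation}\label{back}
A=-h^2/K,\qquad w'=-r\Pi/h,\qquad C=ra^2/h .
\end{equation}
Computing $\kappa$ from \eqref{eym} gives the constraint
\begin{equation}\label{con}
h(h-2\kappa)=E+M-K,\quad\text{that is,}\quad N^2:=g^2+K=\kappa^2+E+M,
\end{equation}
where $N>0$. By \eqref{div} and the derivative of \eqref{con},
\begin{equation}\label{tau}
\dot r=-hr,\quad \dot w=r^2\Pi,\quad \dot\Pi=a^2wV,\quad \dot h=K-M,\quad \dot\kappa=E-M,\quad \dot g=K-E .
\end{equation}
If $V$ is frozen and $E$ is neglected, then $\log(2M)$ solves the Liouville equation in $\tau$.

We now scale by $N$. Put $ds=N\,d\tau$ and
\[
X=(k,p,q)=\frac{(\kappa,\sqrt2\,r\Pi,aV)}N,\qquad (\ga,\nu)=\frac{(g,ar)}N .
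\]
Then $k^2+p^2+q^2=\ga^2+\nu^2=1$, $rq=\nu V$ and $h=N(\ga+k)$. The equations become
\begin{equation}\label{sys}
\begin{aligned}
k_s&=p^2-q^2+\ga p^2k, & \ga_s&=(1-p^2)\nu^2,\\
p_s&=(\ga p^2-\ga-k)p+\sqrt2\,w\nu q,\qquad & r_s&=-(\ga+k)r,\\
q_s&=(\ga p^2+k)q-\sqrt2\,w\nu p, & w_s&=rp/\sqrt2,\\
N_s&=-\ga p^2N, & a_s&=ka .
\end{aligned}
\end{equation}
For data near a given $\xi_*\in\cH$, we put $s=0$ at a fixed interior radius close to the horizon of $\xi_*$. The solution then depends continuously on $\xi$. We call a constant \emph{uniform} if it can be chosen independently of $\xi$ near $\xi_*$. For a sequence $\xi_n$, the corresponding functions carry the subscript $n$.

\begin{lemma}\label{lem:glob}
The solution exists for all $s\ge0$ with $h>0$, and $r\to r_-$ as $s\to\infty$. With a uniform constant $c$,
\begin{equation}\label{dec}
|w|\le c(1+s),\qquad (1+|w|)\nu+(1-\ga)\le ce^{-s/5},\qquad h\ge c^{-1}e^{-2s}.
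\end{equation}
\end{lemma}
\begin{proof}
By \eqref{con} and \eqref{tau}, $h_s=Np^2-(\ga-k)h\ge-2h$. Thus $h>0$, $r$ decreases, and $|w_s|\le\rho$. The logarithms of $N,r,a$ have bounded derivatives. So the solution is global in $s$, and \eqref{back} gives a solution of \eqref{eym} with $A<0$. If $r$ tended to a point of the interior, then $s$ would stay bounded. Hence $r\to r_-$.

Put $u=1-p^2=k^2+q^2$. Then $k_s\ge1-2u-\sqrt u\ge3/4-3u$, and so $\int_0^su\ge s/4-2/3$. Since $\ga_s=u(1-\ga^2)$, we have $\ga=\tanh\psi$ and $\nu=1/\cosh\psi$ with $\psi_s=u$. This proves \eqref{dec}.
\end{proof}

From now on, $T$ denotes a time so large that $\ga\ge3/4$ for $s\ge T$. Then $N$ is nonincreasing on $[T,\infty)$, and we write $N_\infty$ for its limit.

\subsection{Limit profiles}
Setting $\ga=1$ and $\nu=0$ in \eqref{sys}, we obtain the following system on the unit sphere:
\begin{equation}\label{lim}
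k_s=(1+k)p^2-q^2,\qquad p_s=(p^2-1-k)p,\qquad q_s=(p^2+k)q .
\end{equation}
By \eqref{dec}, if $\xi_n\to\xi_*$ and $t_n\to\infty$, then a subsequence of $X_n(t_n+\cdot)$ converges locally uniformly to a complete orbit of \eqref{lim}. In particular, the limit set of a single solution $X$ is connected and invariant under \eqref{lim}.

The set $\{pq=0\}$ consists of the equilibria $X_\pm=(\pm1,0,0)$ and two kinds of orbits.
\begin{itemize}
\item The \emph{magnetic} orbits go from $X_+$ to $X_-$. Up to translation, $p=0$, $k=-\tanh s$ and $q^2=\cosh^{-2}s$. These are the bubbles.
\item The \emph{electric} orbits go from $X_-$ to $X_+$. They have $q=0$ and $(\log(1+k))_s=p^2$. Hence $\int p^2ds$ is infinite over each backward half line, and equals $\log2$ over the part where $k\ge0$.
\end{itemize}
On $\{pq\ne0\}$ we put $y=q^2/(1+k)^2$ and $z=p^2/(1+k)^2$. Then $1+k=2/(1+y+z)$, and \eqref{lim} becomes
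\begin{equation}\label{yz}
y_s=(1+k)\,y(1+y-z),\qquad z_s=2(1+k)\,z(y-1).
\end{equation}
The Volterra type function $\cL=y-\log y+z/2-\log z$ satisfies
\begin{equation}\label{lyap}
\cL_s=(1+k)(y-1)^2 .
\end{equation}
It tends to $\infty$ as $pq\to0$, and we set $\cL=\infty$ on $\{pq=0\}$. Its minimum $\ell_0$ is attained at the four \emph{foci}, where $y=1$, $z=2$ and $k=-1/2$.

\begin{lemma}\label{lem:ly}
(i) Every complete orbit of \eqref{lim} in $\{pq\neq0\}$ tends to a focus as $s\to-\infty$.

(ii) For $\ell_1<\ell_2<\infty$ there is a uniform $T$ with the following property. If $\cL(X(s_0))\ge\ell_2$ for some $s_0\ge T$, then $\cL(X(s))>\ell_1$ for all $s\ge s_0$.

(iii) As $s\to\infty$, either $X$ tends to a focus or $pq\to0$.
\end{lemma}
\begin{proof}
An orbit of \eqref{lim} on which $\cL$ is finite and constant has $y\equiv1$, hence $z\equiv2$. Since the sets $\{\cL\le\ell\}$ are compact, the invariance principle gives (i).

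On $\{\cL\le\ell_2\}$, \eqref{dec} and \eqref{lyap} give $(\cL(X))_s\ge-ce^{-s/5}$. This proves (ii). By (ii), $\cL(X(s))$ has a limit. If the limit is infinite, then $pq\to0$. Otherwise $\cL$ is constant on the limit set of $X$, which is therefore a focus.
\end{proof}

The next lemma identifies what follows a close approach to $X_\pm$.

\begin{lemma}\label{lem:exit}
Suppose $\xi_n\to\xi_*$, $s_n\to\infty$ and $X_n(s_n)\to X_\pm$. Suppose there is a first time $t_n>s_n$ with $|k_n(t_n)|=3/4$. Then, up to a subsequence, $X_n(t_n+\cdot)$ converges to a magnetic orbit in the case of $X_+$, and to an electric orbit in the case of $X_-$. In the latter case, $N_n(t_n)\to0$.
\end{lemma}
\begin{proof}
Since $X_\pm$ are equilibria, $t_n-s_n\to\infty$. The limit orbit therefore has $\pm k\ge3/4$ on $(-\infty,0]$, with equality at $0$. Lemma \ref{lem:ly}(i) and the list above leave only the stated possibility. The last assertion follows from $(\log N)_s=-\ga p^2$, because $\int_{-\infty}^0p^2ds=\infty$ on an electric orbit.
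\end{proof}

\section{Solutions with finitely many bubbles}\label{sec:fin}
We say that a solution is \emph{settled after $T$} if $|k|\ge3/4$ on $[T,\infty)$. For type (I), we define the end parameter $\theta=(r_-,w(r_-))$. For type (S), $\theta$ consists of $(m_0,\beta_0)$ from Lemma \ref{lem:loc} and the sign of $w(0)$.

\begin{lemma}\label{lem:set}
Let a solution be settled after $T$. If $k\ge3/4$ there, it is of type (S), and $X\to X_+$. If $k\le-3/4$ there, it is of type (I), $X\to X_-$, and $\Pi\to0$. In both cases $N_\infty>0$.

If $\xi_n\to\xi_*$ and all $\xi_n$ are settled after the same $T$, then $\theta(\xi_n)\to\theta(\xi_*)$, and $w_n$ converges uniformly on $s\ge0$.
\end{lemma}
\begin{proof}
The terms $w\nu p$ and $w\nu q$ in \eqref{sys} are $O(e^{-s/5})$.

First let $k\ge3/4$. The coefficient of $p$ in its equation is at most $-3/4$, and that of $q$ is at least $3/4$. Since $q$ is bounded, $p,q=O(e^{-s/5})$. Hence $1-k$ decays exponentially, $N$, $re^{2s}$ and $\nu e^s$ have positive limits, and $w$ converges. Using the equation for $q$ again, we get $q=O(e^{-6s/5})$. It follows that
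\[
V=rq/\nu\to0,\qquad \Pi_s=Nw\nu q/r=O(e^{-s/5}).
\]
Thus $w\to\pm1$, $\Pi$ converges and $h\to2N_\infty$. By \eqref{back}, $w'/r$ converges and $2m=r+r(\ga+k)^2/\nu^2$ has a positive limit. Lemma \ref{lem:loc}(ii) gives type (S).

Now let $k\le-3/4$. By Lemma \ref{lem:ly}(iii) and the invariance of the limit set, $X\to X_-$. The coefficient of $q$ is at most $7/16-3/4<-1/5$, so $q=O(e^{-s/5})$. By \eqref{con},
\begin{equation}\label{gk}
\ga+k=\frac{p^2+q^2-\nu^2}{\ga-k}.
\end{equation}
Since $\ga\ge3/4$ and $\ga-k\ge3/2$, the coefficient of $p$ is at least $-q^2$. Therefore $|p|_s\ge-ce^{-s/5}$ almost everywhere, and $p\to0$ implies $p=O(e^{-s/5})$.

Consequently $N$, $r$ and $ae^s$ have positive limits, $w$ converges, and $h,\Pi\to0$. By \eqref{tau}, $h_s$ and $\Pi_s$ are $O(e^{-2s})$. Hence $h$, $\Pi$ and $r-r_-$ are $O(e^{-2s})$. The lower bound for $h$ in \eqref{dec} and \eqref{back} now show that $w'$ is bounded, $A\to0$, and $A/(r-r_-)\le-c^{-1}$. By \eqref{eym}, $A'\to(r_-^2-V(r_-)^2)/r_-^3$, and this limit is negative. Lemma \ref{lem:loc}(i) gives type (I).

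All these estimates are uniform for data settled after the same $T$. This gives the last assertion.
\end{proof}

\section{Infinite sequence of bubbles}\label{sec:inf}
\subsection{Proof of Theorem \ref{thm1}}
Where $V\Pi\ne0$, the definitions and \eqref{tau} give
\begin{equation}\label{frz}
\frac\nu{|pq|}=\frac N{\sqrt2\,|V\Pi|},\qquad (\log|\Pi|)_s=\frac{w}{V\Pi}Nq^2,\qquad (\log|V|)_s=-\frac{w}{V\Pi}Np^2 .
\end{equation}

\begin{lemma}\label{lem:frz}
Suppose that at some time $s_0\ge T$,
\begin{equation}\label{crit}
(1+|w|)N\le\eta|V\Pi|,\qquad \eta:=1/100 .
\end{equation}
Then $V$ and $\Pi$ have finite nonzero limits as $s\to\infty$, and $w$ converges.
\end{lemma}
\begin{proof}
The subscript $0$ denotes values at $s_0$. Consider the maximal interval starting at $s_0$ on which $V/V_0$ and $\Pi/\Pi_0$ lie in $[1/2,2]$. By \eqref{frz}, $r_0/|V_0|=\nu_0/|q_0|\le\eta$. Hence $\nu/|q|=r/|V|\le2\eta$ on this interval, and in particular $\nu^2\le q^2/2$. We integrate $h_s=N(\nu^2-q^2)$ and $g_s=N(\nu^2-p^2)$, using $h,g>0$. This gives
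\[
\int Nq^2ds\le2h_0\le4N_0,\qquad \int Np^2ds\le g_0+2N_0\le3N_0 .
\]
Moreover, $|w|\le\sqrt{1+2|V_0|}\le2(1+|w_0|)$, so that $|w/(V\Pi)|\le8\eta/N_0$. By \eqref{frz}, the total variations of $\log|V|$ and $\log|\Pi|$ are at most $32\eta<\log2$. The interval is therefore $[s_0,\infty)$, and the limits exist.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The four types exclude each other. By \eqref{back},
\begin{equation}\label{obs}
\frac{V^2}{r^2|A|}=\frac{q^2}{(\ga+k)^2},\qquad 2w'^2=\frac{p^2}{(\ga+k)^2}.
\end{equation}
Suppose first that $X$ tends to a focus. Then $r\to0$ and $N\to0$. By \eqref{dec} and \eqref{frz}, condition \eqref{crit} holds at large times. Lemma \ref{lem:frz} and \eqref{obs} give type (P).

Otherwise $pq\to0$. If $k$ has no zeros for large $s$, the limit set of $X$ contains no magnetic or electric orbit. It is then $X_+$ or $X_-$, and Lemma \ref{lem:set} gives type (S) or (I).

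It remains to consider the case where $k$ has arbitrarily large zeros. At these zeros, $|k_s|=|p^2-q^2|\to1$. So the late zeros are simple, and we label them $s_1<\sigma_1<s_2<\sigma_2<\cdots\to\infty$, with $k_s(s_j)<0$. The $s_j$ are the local maximum points of $a$. Since $p(s_j)\to0$ and $q(\sigma_j)\to0$, the functions $(k,p^2,q^2)(s_j+\cdot)$ converge to those of a magnetic orbit, and $(k,p^2,q^2)(\sigma_j+\cdot)$ to those of an electric orbit.

It follows that $\int(\ga+k)ds=\int p^2ds=\infty$, so $r\to0$ and $N\to0$. On a magnetic orbit, $q^2/(1+k)^2=(1-k)/(1+k)$ takes every positive value. The same is true of $p^2/(1+k)^2$ on an electric orbit. By \eqref{obs}, the solution is of type (O). Finally, $M=N^2q^2$ and $N(s_j+\cdot)/\mu_j\to1$ locally uniformly. This yields \eqref{bubble}.
\end{proof}

The proof shows that the types (I) and (S) are exactly the settled ones, and that $N_\infty=0$ for the types (P) and (O). It also gives the following criterion.

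\begin{lemma}\label{lem:crit}
There is a uniform $T$ with the following property. If \eqref{crit} and $\cL(X)\ge\ell_0+2$ hold at some time $s_0\ge T$, then the solution is regular of type (O).
\end{lemma}
\begin{proof}
Lemma \ref{lem:frz} excludes (S), where $V\to0$, and (I), where $\Pi\to0$. Lemma \ref{lem:ly}(ii) excludes (P).
\end{proof}

\subsection{Balance between adjacent bubbles}
Consider a regular solution of type (O), and put $N_j=N(s_j)\sim\mu_j$ and $p_j=p(s_j)$. By \eqref{obs}, $x_j\sim16/p_j^2\to\infty$. The third equation in \eqref{eym} reads $(\log C)_s=-p^2/(\ga+k)$. Integrating it between two bubbles, we obtain the balance identity
\begin{equation}\label{bal}
\log\frac{C(r_j)}{C(r_{j+1})}=I_j:=\int_{s_j}^{s_{j+1}}\frac{p^2}{\ga+k}\,ds .
\end{equation}

\begin{lemma}\label{lem:gap}
We have $N_j/N_{j+1}\sim x_j$ and $I_j\sim x_j/2$. Moreover, there are $t_j\in(s_j,\sigma_j)$ such that $r(t_j)\sim r_j/2$ and $(\ga+k)^2/q^2=O(1/x_j)$ at $t_j$.
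\end{lemma}
\begin{proof}
Since $N,r\to0$, we have $wN/(V\Pi)\to0$ and $\nu/q=r/V\to0$. By \eqref{sys} and \eqref{frz},
\begin{equation}\label{logs}
(\log|p|)_s=p^2-1-k+o(1),\qquad (\log|q|)_s=p^2+k+o(1).
\end{equation}
At late times, each point with $|k|\le3/4$ is close to a magnetic or electric orbit. It thus lies within bounded distance, in $s$, of a zero of $k$. Hence there is $R$ such that, for large $j$,
\[
k\le-3/4\ \text{ on }[s_j+R,\sigma_j-R],\qquad k\ge3/4\ \text{ on }[\sigma_j+R,s_{j+1}-R].
\]
On the first interval, \eqref{logs} gives $(\log|q|)_s\le-1/4$ and $(\log|q/p|)_s\le-1/3$. The ratio $|q/p|$ tends to $\infty$ at its left end and to $0$ at its right end. Fix $\delta\in(0,1]$, and let $t_j$ be the point of this interval where $|q/p|=\delta$. Then $t_j-s_j\to\infty$.

\emph{Step 1: the interval $[s_j,t_j]$.} On $[s_j+R,t_j]$ we have $\delta^2p^2\le q^2\le ce^{-(s-s_j)/2}$. Also $\ga+k\le p^2+q^2$ there, by \eqref{gk}. Dominated convergence gives
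\[
\int_{s_j}^{t_j}p^2ds\to0,\qquad \int_{s_j}^{t_j}(\ga+k)ds\to\int_0^\infty(1-\tanh s)ds=\log2 .
\]
Thus $N(t_j)\sim N_j$ and $r(t_j)\sim r_j/2$. Since $\Pi$ converges, $p(t_j)\sim p_j/2$. By \eqref{gk},
\begin{equation}\label{ht}
h(t_j)\sim(1+\delta^2)\frac{N_jp_j^2}8\sim2(1+\delta^2)\frac{N_j}{x_j}.
\end{equation}
Taking $\delta=1$ proves the last assertion of the lemma.

The decay of $q$ also gives $t_j-s_j=O(\log x_j)$. By \eqref{gk} and $\nu\le|q|$, we have $\ga+k\ge p^2/2$. So this interval contributes $O(\log x_j)$ to $I_j$.

\emph{Step 2: the interval $[t_j,\sigma_j]$.} Here
\[
|(\log h)_s|=\frac{q^2-\nu^2}{\ga+k}\le\frac{2q^2}{p^2},
\]
and the integral of the right side is at most $3\delta^2+o(1)$. By \eqref{ht}, $h=(2+O(\delta^2)+o(1))N_j/x_j$ throughout the interval.

Next, $p^2/(\ga+k)=-\Pi^2h^{-2}(r^2)_s$. At $t_j$ we have $\Pi^2r^2=N^2p^2/2\sim2N_j^2/x_j$. At $\sigma_j$ we have $\Pi^2r^2/h^2\to1/2$. Hence this interval contributes $(1/2+O(\delta^2)+o(1))x_j$ to $I_j$.

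\emph{Step 3: the interval $[\sigma_j,s_{j+1}]$.} On $[\sigma_j+R,s_{j+1}]$ we have $k\ge0$ and $p^2\le1/2$ for large $j$. So $(\log|p|)_s\le-1/3$ there. Dominated convergence gives $\int_{\sigma_j}^{s_{j+1}}p^2ds\to\log2$. This interval therefore contributes $O(1)$ to $I_j$, and
\[
N_{j+1}\sim N(\sigma_j)/2\sim h(\sigma_j)/2=(1+O(\delta^2)+o(1))N_j/x_j .
\]
Since $\delta$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
For a regular solution of type (O), we have $(1+|w|)N/|V\Pi|\to0$ and $\cL\to\infty$. So the conditions of Lemma \ref{lem:crit} hold strictly at some large time, and they persist for nearby data. This proves the openness.

The first formula in \eqref{rec} is contained in Lemma \ref{lem:gap}. Let $V_\infty$ and $\Pi_\infty$ be the limits of $V$ and $\Pi$. At $s_j$ we have $h\sim N_j$ and $a^2V^2\sim N_j^2$. Hence
\[
C(r_j)\sim\frac{r_jN_j}{V_\infty^2},\qquad x_j\sim\frac{8N_j^2}{r_j^2\Pi_\infty^2}.
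\]
Inserting the first relation into \eqref{bal}, we get $\log(r_j/r_{j+1})+\log x_j\sim x_j/2$. This is the second formula in \eqref{rec}. The second relation gives $x_{j+1}\sim x_j^{-1}(r_j/r_{j+1})^2$, and the third formula follows.

Finally, $2m=r+(\ga+k)^2V^2/(q^2r)$. At $s_j$ this is asymptotic to $V_\infty^2/r_j$, which tends to infinity. At $t_j$ it is $O(r_j+1/(x_jr_j))$. By \eqref{rec}, $x_{j+1}r_{j+1}/(x_jr_j)\sim x_j^{-2}r_j/r_{j+1}\to\infty$. Thus $x_jr_j\to\infty$, and $m\to0$ along $t_j$.
\end{proof}

\section{Concentration and oscillation of colored black holes}\label{sec:bh}
We first show that narrowly missing an inner horizon forces an infinite sequence of bubbles.

\begin{proposition}\label{prop:ins}
Let $\xi_*$ be of type (I). There is $T$ such that every $\xi$ near $\xi_*$ is either of type (I) and settled after $T$, or regular of type (O).
\end{proposition}
\begin{proof}
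Choose $T$ so that $k\le-7/8$ on $[T,\infty)$ for $\xi_*$. Let $\xi_n\to\xi_*$ be a sequence of data that are not settled after $T$. It suffices to show that a subsequence is regular of type (O).

Let $t_n>T$ be the first time with $k_n=-3/4$. By continuous dependence, $t_n\to\infty$, and there are $s_n<t_n$ with $s_n\to\infty$ and $X_n(s_n)\to X_-$. Lemma \ref{lem:exit} gives $N_n(t_n)\to0$ and $\cL(X_n(t_n))\to\infty$.

Put $J=g+2w\Pi$. By \eqref{tau},
\[
\Pi_s=\frac{a^2}N\,wV,\qquad J_s=\frac{a^2}N\,(r^2+2w^2V).
\]
On $[T,t_n]$ we have $(\log(a^2/N))_s=2k+\ga p^2\le-1$. With \eqref{dec}, both derivatives above are bounded by $c(1+s)^4e^{-s}$. By dominated convergence, $\Pi_n(t_n)$ and $J_n(t_n)$ tend to the limits of $\Pi$ and $J$ for $\xi_*$. These limits are $0$ and $N_\infty(\xi_*)>0$.

Since $|g_n(t_n)|\le N_n(t_n)\to0$, we obtain $2w_n\Pi_n\to N_\infty(\xi_*)$ and $|w_n|\to\infty$ at $t_n$. Therefore
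\[
\frac{(1+|w_n|)N_n}{|V_n\Pi_n|}\sim\frac{N_n}{|w_n\Pi_n|}\to0\qquad\text{at }t_n,
\]
and Lemma \ref{lem:crit} applies.
\end{proof}

The following fact about the exterior belongs to the known description of the limit of many nodes; compare \cite{BFM}. We include a short proof.

\begin{lemma}\label{lem:ext}
Let $\rho>1$ and $\omega_0>0$. Among the colored black holes with horizon radius $\rho$ and $|\omega|\ge\omega_0$, the number of zeros of $w$ in $(\rho,\infty)$ is bounded.
\end{lemma}
\begin{proof}
Here $c$ depends only on $\rho$. The function $C$ is increasing and $t^{-2}$ is decreasing. So \eqref{div} and Chebyshev's integral inequality give
\[
CrA\ge(1-\rho^{-2})\int_\rho^rC\,dt,\qquad |CAw'|\le\int_\rho^r\frac C{t^2}\,dt\le\frac1{\rho r}\int_\rho^rC\,dt .
\]
Hence $|w'|\le c$, and $C(t)\ge(t/r)^cC(r)$ for $t\le r$. It follows that $A\ge(r-\rho)/(cr)$. Also $A\le1$, since $(rA)'\le1$.

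By \eqref{eym}, $|w''|\le c/r$ for $r\ge2\rho$. Interpolating with $|w|\le1$ on $[r,r+\sqrt r]$, we get $|w'|\le c/\sqrt r$. Thus $(rA)'=1+O(1/r)$, and $A\to1$ uniformly. The function $H=2r^2Aw'^2+1-V^2$ satisfies
\[
H'=2rw'^2\bigl(3A-1+V^2/r^2-2Aw'^2\bigr).
\]
So there is $R=R(\rho)$ such that $H'\ge rw'^2$ for $r\ge R$.

By these bounds and continuous dependence, any sequence of our solutions has a subsequence converging in $C^1([\rho,R])$ to a solution with $\omega\neq0$. For this limit, $w$ has only simple zeros. Hence the number of zeros in $[\rho,R]$ is bounded, and $H(R)\ge\varepsilon$ for some fixed $\varepsilon>0$.

For $r\ge R$ we have $\varepsilon\le H\le2r^2w'^2+2w^2$. Thus $r|w'|\ge\sqrt\varepsilon/2$ wherever $|w|\le\sqrt\varepsilon/2$. Each crossing of this strip raises $H$ by at least $\varepsilon/2$. Since $H\le1$ at critical points of $w$, there are at most $2/\varepsilon+2$ zeros beyond $R$.
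\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The datum $\xi_*=(\rho,0)$ is of type (I), with $w\equiv0$ and $A=(r-\rho)(r-1/\rho)/r^2$. By the symmetry $w\mapsto-w$, it suffices to consider $\omega>0$. If the first assertion fails, Proposition \ref{prop:ins} gives $\omega_n\to0^+$ such that $(\rho,\omega_n)$ is of type (I) and settled after a common $T$. By Lemma \ref{lem:set}, $|w_n|<1$ in the whole interior for large $n$.

By \eqref{div}, $\Pi_n>0$ just inside the horizon. As long as $\Pi_n>0$, equations \eqref{tau} show that $w_n$ increases, so $0<w_n<1$, and then $\Pi_n$ increases as well. Hence $\Pi_n$ is positive and increasing for all times. This contradicts $\Pi_n\to0$ as $s\to\infty$.

The second assertion follows from Lemma \ref{lem:ext}, because a colored black hole has $\omega\neq0$.
\end{proof}

\section{Generic oscillation}\label{sec:gen}
\subsection{Local structure of the exceptional data}
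For $\varepsilon>0$ we define
\[
Z^I_\varepsilon=\{\xi\text{ of type (I)}\ |\ r_-\ge\varepsilon\},\qquad Z^S_\varepsilon=\{\xi\text{ of type (S)}\ |\ N_\infty\ge\varepsilon\}.
\]

\begin{lemma}\label{lem:Z}
Let $Y\in\{I,S\}$. The set $Z^Y_\varepsilon$ is closed in $\cH$. Each $\xi_*\in Z^Y_\varepsilon$ is the center of a disc $U$ on which there is an analytic function $F$ with the following properties.
\begin{enumerate}
\item[(a)] $F=0$ on $Z^Y_\varepsilon\cap U$.
\item[(b)] If $F\equiv0$, then all data in $U$ are of type (Y), and $\theta$ is analytic on $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\xi_n\in Z^Y_\varepsilon$ and $\xi_n\to\xi_*\in\cH$. We claim that $\xi_*\in Z^Y_\varepsilon$ and $\theta(\xi_n)\to\theta(\xi_*)$.

If $Y=I$, then $r\ge\varepsilon$ for $\xi_*$, so $\xi_*\in Z^I_\varepsilon$. Proposition \ref{prop:ins} and Lemma \ref{lem:set} give the claim.

If $Y=S$, then $N_\infty(\xi_*)\ge\varepsilon$ by the monotonicity of $N$. So $\xi_*$ is of type (I) or (S), and Proposition \ref{prop:ins} excludes (I). Choose $T$ with $k\ge7/8$ on $[T,\infty)$ for $\xi_*$. Suppose that infinitely many $\xi_n$ are not settled after $T$. By Lemma \ref{lem:exit}, they follow a magnetic orbit, so $X_n(s_n')\to X_-$ for some $s_n'\to\infty$. Being of type (S), they later reach $k=-3/4$. Lemma \ref{lem:exit} then gives $N_\infty(\xi_n)\to0$, a contradiction. Now Lemma \ref{lem:set} proves the claim.

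Fix $\bar r$ slightly larger than $r_-(\xi_*)$, and consider the solutions of Lemma \ref{lem:loc} with parameters $\theta$ near $\theta(\xi_*)$. For $Y=I$, the map $\theta\mapsto(A,w)(\bar r)$ is a local analytic diffeomorphism, since $A'(r_-)\ne0$. For $Y=S$, the same holds for $\theta\mapsto(m,w'/r)(\bar r)$, which is close to the identity. So the values $(A,w,w')(\bar r)$ of these solutions form an analytic surface in $\mathbb R^3$, parametrized by $\theta$.

Let $F$ be a local defining function of this surface, composed with the analytic map $\xi\mapsto(A,w,w')(\bar r)$. Then (a) follows from the claim, and (b) from uniqueness for the initial value problem at $\bar r$.
\end{proof}

\begin{lemma}\label{lem:noopen}
The function $F$ in Lemma \ref{lem:Z} does not vanish identically.
\end{lemma}
\begin{proof}
Let $G$ be the set of data having a neighborhood that consists of data of type (Y) and on which $\theta$ is analytic. We must show that the open set $G$ is empty.

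\emph{Step 1: a conserved quantity.} Let $\partial$ be a derivative with respect to $\xi$ at fixed $r$. Differentiating $(rA)'=1-V^2/r^2-2Aw'^2$ gives
\[
(Cr\,\partial A)'=4CwV\,\partial w/r^2-4CAw'\,\partial w' .
\]
By \eqref{div}, the quantity $Q=C(r\,\partial A+4Aw'\partial w)$ is therefore independent of $r$. On $G$, Lemma \ref{lem:loc} allows us to evaluate it at both ends of the interior.

At a zero of $A$ we have $\kappa=Cr^2A'/2$. So at $r=\rho$,
\[
Q=-2\kappa_0\,\partial\log\rho,\qquad \kappa_0:=\frac{\rho^2-(1-\omega^2)^2}{2\rho}>0 .
\]
For type (I), $\kappa\to-N_\infty$, and so $Q=2N_\infty\,\partial\log r_-$. For type (S), $h\to2m_0C(0)=2N_\infty$ and $Aw'\partial w\to0$, and so $Q=-2N_\infty\,\partial\log m_0$.

For $Y=I$, we conclude that $r_-$ is locally independent of $\omega$ on $G$. For $Y=S$, the same is true of $m_0$, and hence of $\kappa_0/N_\infty=\rho\,\partial_\rho\log m_0$.

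\emph{Step 2: continuation in $\omega$.} Suppose $G\neq\emptyset$. Fix $\rho$ and a component $\mathcal I$ of the nonempty set $\{\omega\ |\ (\rho,\omega)\in G\}$. Assume that $\mathcal I$ has an endpoint $\omega_*$ with $\xi_*=(\rho,\omega_*)\in\cH$. By Step 1, there is $\varepsilon>0$ such that $(\rho,\omega)$ is an interior point of $Z^Y_\varepsilon$ for all $\omega\in\mathcal I$ near $\omega_*$.

By Lemma \ref{lem:Z}, $\xi_*\in Z^Y_\varepsilon$, and the function $F$ at $\xi_*$ vanishes on an open set. Thus $F\equiv0$ and $\xi_*\in G$, which is impossible. So $\mathcal I$ is a whole component of $\{\omega\ |\ |1-\omega^2|<\rho\}$. By symmetry we may assume $1\in\mathcal I$. As $(\rho,1)$ is the Schwarzschild datum, $Y=S$.

\emph{Step 3: data near the Schwarzschild solution.} Put $\phi=1-w$. Since $(\rho,1)\in G$, Lemma \ref{lem:loc} gives $\sup_{0<r\le\rho}|\phi|/r^2\to0$ as $\omega\to1$. The function $W=CA(r^2\phi'-2r\phi)$ vanishes at $r=\rho$ and tends to $0$ as $r\to0^+$. On the other hand, by \eqref{div},
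\[
W'=-C\phi^2\Bigl(3-\phi-\frac{2\phi(2-\phi)^2}{r^2}\Bigr).
\]
For $\omega\neq1$ close to $1$, this is nonpositive on $(0,\rho)$ and negative near $\rho$. This contradiction shows that $G$ is empty.
\end{proof}

\begin{lemma}\label{lem:P}
The data of type (P) are contained in a countable union of compact null sets.
\end{lemma}
\begin{proof}
Where $V\ne0$ and $\ga>0$, substitute $\nu=rq/V$ and $\ga=\sqrt{1-\nu^2}$ in \eqref{sys}. This gives a smooth system for $(X,r,w)\in S^2\times\mathbb R^2$ near $r=0$. A solution of type (P) converges to an equilibrium at which $X$ is a focus, $r=0$ and $w\neq\pm1$. By \eqref{yz}, the eigenvalues there are $(1\pm i\sqrt{15})/4$ in the $X$ directions, together with $-1/2$ and $0$.

By the center-stable manifold theorem, all forward orbits staying in a small neighborhood of this equilibrium lie on a $C^1$ graph $X=\mathcal X(r,w)$. Countably many such neighborhoods cover all these equilibria. Hence there are countably many pairs $(\bar r,\Gamma)$, with $\bar r>0$ rational and $\Gamma\subset\mathbb R^3$ a compact $C^1$ arc, such that each solution of type (P) satisfies $(A,w,w')(\bar r)\in\Gamma$ for one of them.

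The map $\xi\mapsto(A,w,w')(\bar r)$ is analytic and injective on the open set of data whose interior contains $\bar r$. So it has rank two outside a null set. The preimage of $\Gamma$ is therefore null, and it is $\sigma$-compact.
\end{proof}

\subsection{Proof of Theorem \ref{thm4}}
By Lemmas \ref{lem:Z} and \ref{lem:noopen}, each of the closed sets $Z^I_{1/n}$ and $Z^S_{1/n}$, $n\in\mathbb N$, is locally contained in the zero set of a nonzero analytic function. Hence it is null. These sets cover all data of types (I) and (S). By Theorem \ref{thm1} and Lemma \ref{lem:P}, the data not of type (O) thus lie in a countable union of closed null sets. Such a union is null and meagre. \qed

\begin{thebibliography}{99}
\bibitem{BK} R. Bartnik and J. McKinnon, Particlelike solutions of the Einstein--Yang--Mills equations, Phys. Rev. Lett. 61 (1988).
\bibitem{Bi} P. Bizo\'n, Colored black holes, Phys. Rev. Lett. 64 (1990).
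\bibitem{BFM} P. Breitenlohner, P. Forg\'acs and D. Maison, Static spherically symmetric solutions of the Einstein--Yang--Mills equations, Comm. Math. Phys. 163 (1994).
\bibitem{BLM} P. Breitenlohner, G. Lavrelashvili and D. Maison, Mass inflation and chaotic behaviour inside hairy black holes, Nuclear Phys. B 524 (1998).
\bibitem{DGZ} E. E. Donets, D. V. Gal'tsov and M. Yu. Zotov, Internal structure of Einstein--Yang--Mills black holes, Phys. Rev. D 56 (1997).
\bibitem{KM} H. P. K\"unzle and A. K. M. Masood-ul-Alam, Spherically symmetric static $SU(2)$ Einstein--Yang--Mills fields, J. Math. Phys. 31 (1990).
\bibitem{LV} W. Li and M. Van de Moortel, Kasner bounces and fluctuating collapse inside hairy black holes with charged matter, Ann. PDE 11 (2025).
\bibitem{MM} J. B. McLeod and K. B. McLeod, The critical Sobolev exponent in two dimensions, Proc. Roy. Soc. Edinburgh Sect. A 109 (1988).
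\bibitem{N} D. Naimen, Concentration and oscillation analysis of positive solutions to semilinear elliptic equations with exponential growth in a disc, arXiv preprint (2024).
\bibitem{Ri} H. Ringstr\"om, The Bianchi IX attractor, Ann. Henri Poincar\'e 2 (2001).
\bibitem{SW} J. A. Smoller and A. G. Wasserman, Investigation of the interior of colored black holes and the extendability of solutions of the Einstein--Yang/Mills equations, Comm. Math. Phys. 194 (1998).
\bibitem{SWY} J. A. Smoller, A. G. Wasserman and S.-T. Yau, Existence of black hole solutions for the Einstein--Yang/Mills equations, Comm. Math. Phys. 154 (1993).
\bibitem{VG} M. S. Volkov and D. V. Gal'tsov, Non-Abelian Einstein--Yang--Mills black holes, JETP Lett. 50 (1989).
\bibitem{We} M. Weaver, Dynamics of magnetic Bianchi VI$_0$ cosmologies, Classical Quantum Gravity 17 (2000).
\bibitem{Z} M. Yu. Zotov, Dynamical system analysis for the Einstein--Yang--Mills equations, J. Math. Phys. 41 (2000).
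\end{thebibliography}
\end{document}
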